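\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath, amsfonts}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{thm}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\numberwithin{equation}{section}

\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof#1:}}
\newcommand{\BOX}{\rule{2mm}{2mm}\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The B\"ottcher coordinate and slices of Julia sets for H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A slice of a complex H\'enon map is the intersection of its forward filled Julia set with a holomorphic disk. A conformal equivalence between slices of two maps gives rise to a correspondence between unstable manifolds that follows level sets of the B\"ottcher functions, and this correspondence is algebraic. It follows that two H\'enon maps have a proper slice in common, however small, if and only if they have polynomially conjugate iterates. It also follows that a H\'enon map with a proper slice contained in a smooth curve is conjugate to a real map of maximal entropy.
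\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that a H\'enon map can be recovered, up to iteration and conjugacy, from an arbitrarily small one-dimensional piece of its Julia set. We assume nothing about hyperbolicity, connectivity, or the Jacobian.

In one complex variable, the filled Julia set of a polynomial determines the Green function, and hence the B\"ottcher coordinate up to a rotation. This is the classical reason why the Julia set nearly determines the polynomial. Local versions, in which only small pieces of two Julia sets are conformally equivalent, go back to Levin \cite{Le}. They were developed by Dujardin, Favre, and Gauthier \cite{DFG} and by Ji and Xie \cite{JX}.

In two variables, by a H\'enon map we mean a finite composition of maps
\[(x,y)\mapsto (P(x)-\delta y,\;x),\]
where $P$ is a monic polynomial of degree at least $2$ and $\delta\ne0$. Every polynomial automorphism of $\C^2$ with positive entropy is conjugate to such a map \cite{FM}. Let $K^\pm$ be the set of points with bounded forward (backward) orbit, and let $G^\pm$ be the Green functions. Given a holomorphic map $\alpha$ from the open unit disk $\D$ to $\C^2$, we call $\alpha^{-1}(K^+)$ a {\bf slice}. The slice is {\bf proper} if it is neither empty nor all of $\D$. Its boundary in $\D$ is the support of the {\bf slice measure} $\Delta(G^+\circ\alpha)$.

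Following Hubbard, one usually looks at a H\'enon map by drawing the slice of $K^+$ along the unstable manifold of a saddle point. Bedford and Smillie \cite{BS6} raise the problem of which properties of the map can be read from such a picture, and prove that the connectivity of the Julia set is one of them. Does the picture determine the map? As far as we know this question has remained open. The known rigidity theorems begin with more data: the Green function on $\C^2$ (Lamy \cite{La}), a Zariski dense set of periodic points (Dujardin and Favre \cite{DF}), the equilibrium measure (Dujardin \cite{D}), a biholomorphic or real-analytic conjugacy (Cantat and Dujardin \cite{CD1, CD2}), or the multipliers of all cycles \cite{CD3}. We show that one slice is enough, along any disk.

\begin{thm}\label{sets}
Two H\'enon maps $f$ and $g$ have a proper slice in common, $\alpha^{-1}(K^+_f)=\beta^{-1}(K^+_g)$, if and only if there are integers $m,n\ge1$ and a polynomial automorphism $h$ of $\C^2$ such that
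\begin{equation}\label{conj}
h\circ f^m=g^n\circ h.
\end{equation}
\end{thm}

Since the disks may be shrunk and reparametrized, this covers any local conformal equivalence between slices. Iterates cannot be avoided, as $f$ and $f^2$ have the same slices. The theorem follows from a statement about measures.

\begin{thm}\label{measures}
If a slice measure of $f$ and a slice measure of $g$ are not mutually singular, then \eqref{conj} holds for some $m$, $n$, and $h$.
\end{thm}

Our starting point is a result of Mummert \cite{Mu}. For a family of hyperbolic, unstably connected maps, the holomorphic motion of Buzzard and Verma \cite{BV} follows level sets of the B\"ottcher function, and is therefore conformal on the escaping part of each unstable manifold. We use this idea in the opposite direction. A conformal map between unstable manifolds that respects $G^+$ must follow level sets of the B\"ottcher functions. These functions differ from a coordinate of $\C^2$ by a bounded amount, so Liouville's theorem applies on the unstable manifold and yields polynomial identities. The outcome is the following.

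\begin{thm}\label{entire}
Let $\psi:\C\to\C^2$ parametrize the unstable manifold of a saddle periodic point of $f$. Let $\xi:\C\to K^-_g$ be a holomorphic map such that
\[G^+_g\circ\xi=c\,G^+_f\circ\psi\]
for a constant $c>0$. Then $\xi=h\circ\psi$ for a polynomial automorphism $h$ that satisfies \eqref{conj}.
\end{thm}

We give two applications. Eremenko and van Strien \cite{ES} proved that the Julia set of a rational map lies in a circle as soon as it lies in a smooth curve. For H\'enon maps, Cantat and Dujardin \cite{CD2} proved that the boundary of a slice is never itself a smooth curve. We identify the maps for which it is contained in one.

\begin{cor}\label{real}
If the boundary of a proper slice of $f$ lies in an embedded $C^1$ curve, then $f$ is polynomially conjugate to an automorphism with real coefficients for which $K^+\cap K^-\subset\R^2$. This automorphism has maximal entropy on $\R^2$.
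\end{cor}

The second application is an analogue of the fact that a polynomial with connected Julia set can be deformed only if its filled Julia set has positive area.

\begin{cor}\label{area}
Let $f_a$, $a\in\D$, be a holomorphic family of unstably connected H\'enon maps. If $K^+$ has zero area in the unstable manifold of some saddle of $f_0$, then $f_a$ and $f_0$ have polynomially conjugate iterates for all $a$ near $0$.
\end{cor}

Theorem \ref{entire} is proved in sections 3 through 5, Theorems \ref{sets} and \ref{measures} in section 6, and the corollaries in section 7.

\section{Preliminaries}

Write $f=f_r\circ\dots\circ f_1$, where $f_i(x,y)=(P_i(x)-\delta_iy,x)$ and $\deg P_i=d_i$. The degree of $f$ is $d=d_1\cdots d_r$. We add a subscript $f$ or $g$ to the notation when two maps are present. The following facts are standard; see \cite{BS1}, \cite{HO}, and section 1 of \cite{BS6}, where the roles of $x$ and $y$ are interchanged.

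The functions $G^\pm\ge0$ are continuous and plurisubharmonic. They vanish exactly on $K^\pm$ and are pluriharmonic elsewhere. They satisfy $G^\pm\circ f^{\pm1}=d\,G^\pm$ and $G^\pm(z)\le\log^+\|z\|+O(1)$, and $\max(G^+,G^-)$ is proper. In particular, a sequence of holomorphic maps along which $G^+$ is locally uniformly bounded and $G^-\to0$ is normal, and its limits take values in $K^-$.

For $R$ large, the B\"ottcher function $\varphi$ is holomorphic on $V^+=\{|x|>|y|,\ |x|>R\}$, and there
\begin{equation}\label{phi}
x=\varphi+O(1),\qquad \log|\varphi|=G^+,\qquad \varphi\circ f=\varphi^d.
\end{equation}
For $R_0$ large, $V^+$ contains $K^-\cap\{G^+>R_0\}$.

We need a similar description of $y$. Let $\hat f=f_r^{-1}\circ f\circ f_r$, a H\'enon map whose factors are a cyclic permutation of those of $f$, and let $\hat\varphi$ be its B\"ottcher function. We have
\[f_r^{-1}(x,y)=\big(y,\ (P_r(y)-x)/\delta_r\big).\]
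Set $\chi=\hat\varphi\circ f_r^{-1}$. After increasing $R_0$, on $K^-\cap\{G^+>R_0\}$ we get
\begin{equation}\label{chi}
y=\chi+O(1),\qquad \log|\chi|=G^+/d_r,\qquad \chi\circ f=\chi^d.
\end{equation}
Thus $y=O(|x|^{1/2})$ on this set. The same estimate for $\hat f$ gives, on the same set,
\begin{equation}\label{parabola}
P_r(y)-x=O(|y|^{1/2}).
\end{equation}

The next lemma is well known, and we include its proof.

\begin{lemma}\label{degree}
If $C\subset\C^2$ is an algebraic curve, the degrees of the curves $f^k(C)$, $k\in\mathbb Z$, are unbounded. Hence an $f$-invariant proper algebraic subset of $\C^2$ is finite.
\end{lemma}

\pf{} Suppose the degrees are at most $D$. We may assume $C$ is irreducible. Let $t$ be a local coordinate at a puncture of its normalization. The components of $f^k$ have poles of order at most $D$ there, so $d^kG^+\le D\log(1/|t|)+O(1)$ for each $k\ge0$. Hence $G^+=o(\log(1/|t|))$. So $G^+$ extends subharmonically across the punctures, and it is constant on $C$. The same holds for $G^-$. Then $C$ is bounded, which is absurd. \BOX

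Let $p$ be a saddle periodic point. Passing to an iterate changes neither $K^\pm$ nor $G^\pm$, so we assume that $p$ is fixed, with unstable multiplier $\lambda$. Let $\psi:\C\to W^u(p)\subset K^-$ be an injective holomorphic parametrization with $f\circ\psi(t)=\psi(\lambda t)$. By Lemma \ref{degree}, $\psi(\C)$ is Zariski dense. Throughout the paper we write
\[U=G^+\circ\psi.\]
This function is subharmonic and nonconstant, with $U(0)=0$ and $U(\lambda t)=d\,U(t)$. So it has finite order. Its Laplacian is nonzero, and it has no atoms because $U$ is continuous.

\begin{thm}[Denjoy-Carleman-Ahlfors; see \cite{H}, Chapter 8]\label{dca}
Let $v$ be a nonconstant continuous subharmonic function of finite order on $\C$. For each $R$, the set $\{v>R\}$ has finitely many components, and $v$ is unbounded on each of them.
\end{thm}

\begin{thm}[\cite{BLS}, section 9; see also \cite{DL}, section 5]\label{bls}
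If $G^+$ is not harmonic on an embedded holomorphic disk, then $W^s(p)$ meets the disk transversally at some point. The transverse homoclinic points of $p$ are dense in $J^*$, the closure of the set of saddles.
\end{thm}

We use the following form of the inclination lemma, which comes from \cite{DF}.

\begin{lemma}\label{rescale}
Suppose a holomorphic disk $\alpha$ meets $W^s(p)$ transversally at $\alpha(t_1)$. Then there is $\kappa\ne0$ such that, locally uniformly in $s\in\C$,
\[f^n\circ\alpha(t_1+\kappa\lambda^{-n}s)\to\psi(s).\]
In particular, $t_1$ lies in the support of the slice measure of $\alpha$.
\end{lemma}

\pf{} Take coordinates $(X,Y)$ near $p$ with $\psi(t)=(t,0)$ and $W^s_{loc}(p)=\{X=0\}$. Multiplying $X$ by a function of $Y$, given by a convergent infinite product, we arrange that the first component of $f$ is $\lambda X(1+O(XY))$. The second has modulus at most $\sigma|Y|$ for some $\sigma<1$. Consider an orbit that starts with $X_0=\lambda^{-n}(s+o(1))$, where $s$ is small. Then $|X_kY_k|=O(|\lambda|^{k-n}\sigma^k)$ for $k\le n$, and the sum of these terms tends to $0$. So $(X_n,Y_n)\to(s,0)$. Applied to a forward image of $\alpha$, this gives the convergence for small $s$. The functional equation of $\psi$ extends it to $\C$. The last assertion holds because $U$ is not harmonic. \BOX

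\section{Entire curves with a given Green function}

For a function $v$ on $\C$, let $\cS_f(v)$ be the set of holomorphic maps $\xi:\C\to K^-_f$ with $G^+_f\circ\xi=v$.

\begin{prop}\label{finite}
If $v$ is a nonconstant subharmonic function of finite order, then $\cS_f(v)$ is finite.
\end{prop}

\pf{} Write $\cS=\cS_f(v)$ and fix $\xi_0\in\cS$. Let $T_1,\dots,T_k$ be the components of $\{v>R_0\}$. For $\xi\in\cS$, the quotients $(\varphi\circ\xi)/(\varphi\circ\xi_0)$ and $(\chi\circ\xi)/(\chi\circ\xi_0)$ are holomorphic of modulus one. On $T_j$ they are therefore constants $a_j(\xi)$ and $b_j(\xi)$. By \eqref{phi} and \eqref{chi},
\begin{equation}\label{asymp}
\xi=(a_j\,\varphi\circ\xi_0,\ b_j\,\chi\circ\xi_0)+O(1)\ \text{ on } T_j,\qquad \xi=O(1)\ \text{ off }\bigcup T_j.
\end{equation}
Let $\mathcal V$ be the vector space of all holomorphic maps $\C\to\C^2$ that satisfy \eqref{asymp} for some complex numbers $a_j,b_j$. Since $v$ is unbounded on $T_j$, these numbers are well-defined linear functionals on $\mathcal V$. By Liouville's theorem their common kernel consists of the constant maps. So $\mathcal V$ has finite dimension. Let $Z$ be the Zariski closure of $\cS$ in $\mathcal V$.

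We claim that, for every $n$, the function $a_j$ is the $d^n$th power of a regular function on $Z$. Choose a component $T'\subset T_j$ of $\{v>d^nR_0\}$. For $\xi\in\cS$, the quotient
\[(\varphi\circ f^{-n}\circ\xi)/(\varphi\circ f^{-n}\circ\xi_0)\]
is a constant $a'(\xi)$ on $T'$, and $a'(\xi)^{d^n}=a_j(\xi)$. Consider the entire functions that agree on $T'$, up to a bounded error, with a multiple of $\varphi\circ f^{-n}\circ\xi_0$. That multiple is a linear functional on the space of such functions. Extend it to a linear functional $\ell$ on all entire functions. By \eqref{phi},
\[a'(\xi)=\ell(x\circ f^{-n}\circ\xi).\]
The right side is a polynomial function of $\xi\in\mathcal V$, because $f^{-n}$ is a polynomial map. This proves the claim.

A nonconstant regular function on an irreducible affine variety has a pole at some puncture of some curve in the variety. The order of this pole is not divisible by $d^n$ for all $n$. Hence $a_j$ is constant on each irreducible component of $Z$. The same argument, with $\chi$ and $y$, applies to $b_j$. So the vector $(a_j,b_j)_{j\le k}$ takes finitely many values on $\cS$.

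Two curves in $\cS$ with the same vector differ by a constant $e=(e_1,e_2)$. Apply \eqref{parabola} to both along a sequence on which $v\to\infty$. We get
\[P_r(y+e_2)-P_r(y)-e_1=O(|y|^{1/2}),\]
and $e_2=0$ because $d_r\ge2$. The images of the two curves under $f_r^{-1}$ then differ by $(0,-e_1/\delta_r)$. The same argument for $\hat f$ gives $e_1=0$. \BOX

\begin{cor}\label{line}
Suppose $\supp\Delta U$ lies in a line through $0$. Then $d<|\lambda|$, and $U$ is symmetric about this line.
\end{cor}

\pf{} We may assume the line is $\R$. The support is $\lambda$-invariant and is not $\{0\}$, so $\lambda$ is real. In each half plane $U$ is nonnegative, harmonic, and continuous up to the boundary. So it is the sum of a multiple of $|\im t|$ and the Poisson integral of $U|_\R$. In particular
\[\int_\R \frac{U(t)}{1+t^2}\,dt<\infty.\]
If $d\ge|\lambda|$, this and the relation $U(\lambda t)=d\,U(t)$ force $U|_\R=0$. Then $U$ is invariant under real translations, and the distinct curves $t\mapsto\psi(t+\tau)$, $\tau\in\R$, all belong to $\cS_f(U)$. This contradicts Proposition \ref{finite}. So $d<|\lambda|$. Then $U=o(|t|)$, and $U$ equals the Poisson integral of $U|_\R$ in both half planes. \BOX

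\section{The exponent}

In this section $f$ and $g$ are two H\'enon maps, and $\psi$, $U$, $\lambda$, and $d$ refer to $f$. Suppose $\xi\in\cS_g(cU)$. Where $U$ is large, $\varphi_g\circ\xi$ is locally a constant times $(\varphi_f\circ\psi)^c$. We show that the exponent $c$ is rational.

The map $f$ is {\bf unstably connected} if some component of $\{U>0\}$ is simply connected. This does not depend on the saddle.

\begin{thm}[\cite{BS6}, Theorems 0.1 and 2.1]\label{bs}
If $f$ is unstably connected, then every component $O$ of $\{U>0\}$ is simply connected, and $\varphi\circ\psi$ extends to a holomorphic covering from $O$ onto $\{|\zeta|>1\}$, of modulus $e^U$.
\end{thm}

A logarithm of this covering is a conformal map $w$ from $O$ onto the right half plane $\mathbb H$. If $\lambda O=O$, then $w(\lambda t)-d\,w(t)$ is an imaginary constant. Adding an imaginary constant to $w$, we obtain a unique conformal map
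\begin{equation}\label{w}
w:O\to\mathbb H,\qquad \re w=U,\qquad w(\lambda t)=d\,w(t).
\end{equation}
This is the coordinate on a leaf of the Bedford-Smillie solenoid.

\begin{lemma}\label{arith}
Let $\theta\in\R$. If the sequence $e^{id^n\theta}$ has finitely many limit points, then $\theta\in2\pi\mathbb Q$.
\end{lemma}

\pf{} Write $e^{id^n\theta}=\omega_ne^{i\epsilon_n}$, where $\omega_n$ is a limit point and $\epsilon_n\to0$. The set of limit points is finite and closed under $d$th powers. So for large $n$ we have $\omega_{n+1}=\omega_n^d$ and $\epsilon_{n+1}=d\epsilon_n$. Thus $\epsilon_n=0$ for large $n$, and the sequence takes finitely many values. \BOX

\begin{prop}\label{rational}
If $c>0$ and $\cS_g(cU)$ is nonempty, then $c$ is rational.
\end{prop}

\pf{} Let $\xi\in\cS_g(cU)$. First suppose that $f$ is not unstably connected. Then $\{U>0\}$ contains a smooth Jordan curve $\gamma$ that encloses a zero of $U$. The function $U$ is not harmonic inside $\gamma$, so its flux through $\gamma$ is positive. For large $n$ this flux is $2\pi d^{-n}$ times the winding number of $\varphi_f\circ f^n\circ\psi$ along $\gamma$. So it lies in $2\pi\mathbb Q$. Using $g$ and $\xi$, we see that the flux of $cU$ lies in $2\pi\mathbb Q$ too. Hence $c$ is rational.

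Now suppose that $f$ is unstably connected. By Theorem \ref{dca}, after passing to an iterate we may assume that each component of $\{U>0\}$ is $\lambda$-invariant. By Theorem \ref{bls} there is $t_1\ne0$ such that $\psi(t_1)$ is a transverse homoclinic point. Put $t_n=\lambda^{n-1}t_1$. By Lemma \ref{rescale} there is $\kappa\neq0$ with
\begin{equation}\label{return}
\psi(t_n+\kappa s)\to\psi(s),\qquad U_n(s):=U(t_n+\kappa s)\to U(s).
\end{equation}

Fix a component $O$, its coordinate $w$, and a point $s_0\in O$ at which $w(s_0)$ is real and large. Let $\gamma$ be a path in $O$ from $s_0$ to $\lambda s_0$. For large $n$ we have $U_{n+1}>0$ on $\gamma$. So $t_{n+1}+\kappa s_0$ lies in the same component as
\[t_{n+1}+\kappa\lambda s_0=\lambda(t_n+\kappa s_0).\]
Hence, for large $n$, all the points $t_n+\kappa s_0$ lie in one component $O'$. Let $w'$ be its coordinate, and set $\theta_n=\im w'(t_n+\kappa s_0)$.

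By \eqref{w}, the number $d\theta_n-\theta_{n+1}$ is the flux of $U_{n+1}$ across $\gamma$. It converges to the flux of $U$, which is $\im(w(\lambda s_0)-w(s_0))=0$. It follows that
\[\theta_n=d^n\theta+o(1),\qquad\text{where }\ \theta=\lim d^{-n}\theta_n.\]
We have $\theta\ne0$. Otherwise $w'(t_n+\kappa s_0)$ would converge to the point $w(s_0)$ of $\mathbb H$, which is impossible because $t_n\to\infty$.

On the part of $O'$ where $\re w'$ is large, which is connected, there are constants $\omega,\omega'$ of modulus one such that
\[\varphi_f\circ\psi=\omega e^{w'},\qquad \varphi_g\circ\xi=\omega'e^{cw'}.\]
By \eqref{return}, the first identity shows that $e^{i\theta_n}$ converges. The curves $s\mapsto\xi(t_n+\kappa s)$ lie in $K_g^-$ and have Green functions $cU_n$. So they form a normal family, and all their limits belong to $\cS_g(cU)$. This set is finite by Proposition \ref{finite}. The second identity then shows that $e^{ic\theta_n}$ has finitely many limit points. By Lemma \ref{arith}, both $\theta$ and $c\theta$ lie in $2\pi\mathbb Q$. Since $\theta\ne0$, $c$ is rational. \BOX

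\begin{cor}\label{periodic}
If $\xi\in\cS_g(cU)$ with $c>0$, there are $m,n\ge1$ such that $g^n\circ\xi(t)=\xi(\lambda^mt)$.
\end{cor}

\pf{} Consider the set of $c'>0$ for which $\cS_g(c'U)$ is nonempty. By normality it is closed in $(0,\infty)$. It is invariant under multiplication by $d_f^{\pm1}$ (precompose with $\lambda^{\pm1}$) and by $d_g^{\pm1}$ (postcompose with $g^{\pm1}$). It consists of rational numbers, so the group generated by $d_f$ and $d_g$ is not dense in $(0,\infty)$. Thus $d_f^m=d_g^n$ for some $m,n\ge1$. The map that sends $\eta$ to $t\mapsto g^n\circ\eta(\lambda^{-m}t)$ is then a permutation of the finite set $\cS_g(cU)$. Some power of it is the identity. \BOX

\section{The conjugacy}

Let $\psi$ and $\xi$ be as in Theorem \ref{entire}. Together they give an entire curve $(\psi,\xi)$ in $\C^4$, with coordinates $(x,y,x',y')$. We find an algebraic relation on this curve by a dimension count in the manner of Siegel's auxiliary polynomials.

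\begin{prop}\label{relation}
Some nonzero polynomial vanishes on the curve $(\psi,\xi)$.
\end{prop}

\pf{} By \eqref{phi}, $\varphi/x$ is a bounded holomorphic function of $(1/x,y/x)$ on $V^+$. It extends holomorphically to a neighborhood of the origin, where it takes the value $1$. So $(1/\varphi,y/\varphi)$ are also local coordinates at the origin, and
\begin{equation}\label{expansion}
x=\varphi\cdot A(1/\varphi,\,y/\varphi)
\end{equation}
for a function $A$ holomorphic near $0\in\C^2$. The same holds for $g$.

Fix $R$ large and let $T$ be a component of $\{U>R\}$. On $T$ put $\zeta=\varphi_f\circ\psi$ and $\zeta'=\varphi_g\circ\xi$, so that $|\zeta|=e^U$ and $|\zeta'|=e^{cU}$. With $\epsilon=\min(1,c)/2$, the four functions
\[1/\zeta,\qquad y/\zeta,\qquad 1/\zeta',\qquad y'/\zeta'\]
are $O(e^{-\epsilon U})$ on $T$, by \eqref{chi}. Let $Q$ be a polynomial of degree at most $N$ on $\C^4$. By \eqref{expansion}, on $T$ we have
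\[Q(\psi,\xi)=(\zeta\zeta')^N F(1/\zeta,\,y/\zeta,\,1/\zeta',\,y'/\zeta'),\]
where $F$ is holomorphic on a polydisk about $0$ that does not depend on $Q$. We choose $R$ so large that the arguments of $F$ stay in a smaller polydisk.

Replace $F$ by its Taylor polynomial of degree $L=\lceil(1+c)N/\epsilon\rceil$. The resulting error in $Q(\psi,\xi)$ is bounded on $T$. So, modulo bounded functions, $Q(\psi,\xi)$ is a linear combination on $T$ of the functions
\[(\zeta\zeta')^N\,\zeta^{-i}(\zeta')^{-i'}\,y^j(y')^{j'},\qquad 0\le i,i',j,j'\le L.\]
Two of the monomials $\zeta^{-i}(\zeta')^{-i'}$ with the same value of $i+ci'$ have the same modulus, so they are proportional on $T$. Since $c$ is rational by Proposition \ref{rational}, $i+ci'$ takes only $O(N)$ values. Hence the functions above span a space of dimension $O(N^3)$.

There are finitely many components $T$, and $(\psi,\xi)$ is bounded on $\{U\le R\}$. So the polynomials $Q$ of degree at most $N$ for which $Q(\psi,\xi)$ is bounded on $\C$ form a subspace of codimension $O(N^3)$. The whole space has dimension $\binom{N+4}{4}$. For large $N$ the subspace therefore contains a nonconstant $Q$, and $Q(\psi,\xi)$ is constant by Liouville's theorem. \BOX

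The passage from an invariant variety to an automorphism uses the absence of invariant curves, in the manner of \cite{DF} and \cite{CD1}.

\pf{ of Theorem \ref{entire}} Let $Z\subset\C^2\times\C^2$ be the Zariski closure of the curve $(\psi,\xi)$. It is irreducible, and $\dim Z\le3$ by Proposition \ref{relation}. By Corollary \ref{periodic} it is invariant under $f^m\times g^n$ for some $m,n\ge1$. By Lemma \ref{degree} both $\psi(\C)$ and $\xi(\C)$ are Zariski dense. So both projections $Z\to\C^2$ are dominant, and $\dim Z\ge2$.

Suppose $\dim Z=3$, say $Z=\{Q=0\}$. For generic $z$, the fiber $Z_z=\{z':Q(z,z')=0\}$ is a curve. For each $k\in\mathbb Z$, the curve $g^{nk}(Z_z)$ is the fiber over $f^{mk}(z)$, so its degree is at most $\deg Q$. This contradicts Lemma \ref{degree}. Hence $Z$ is a surface.

Consider the points of $\C^2$ that have no neighborhood over which the first projection $\pi:Z\to\C^2$ is a finite unramified covering with at least one sheet. Let $B$ be the Zariski closure of this set. It is a proper algebraic subset and is invariant under $f^m$, so it is finite. Thus $\C^2\setminus B$ is simply connected. Since $Z$ is irreducible, $Z\setminus\pi^{-1}(B)$ is connected, so it is the graph of a holomorphic map $h$. By Hartogs' theorem $h$ extends to $\C^2$. Being entire and algebraic, $h$ is a polynomial map, and $h\circ\psi=\xi$.

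In the same way there is a polynomial map $h'$ with $h'\circ\xi=\psi$. The identities $h'\circ h={\rm id}$ and $h\circ f^m=g^n\circ h$ hold on $\psi(\C)$, and $h\circ h'={\rm id}$ holds on $\xi(\C)$. By Zariski density they hold on $\C^2$. \BOX

\section{From slices to unstable manifolds}

We reduce Theorems \ref{sets} and \ref{measures} to Theorem \ref{entire} by rescaling twice. In this section $u=G^+_f\circ\alpha$ and $v=G^+_g\circ\beta$. These functions are continuous, nonnegative, subharmonic, and harmonic where they are positive.

\begin{lemma}\label{common}
If $u$ and $v$ have the same zero set $E$, and $E$ is neither empty nor all of $\D$, then $\Delta u$ and $\Delta v$ are not mutually singular.
\end{lemma}

\pf{} Choose a disk $D$, relatively compact in $\D$, that meets both $E$ and its complement. Let $O$ be a component of $D\setminus E$. It is regular for the Dirichlet problem, since $u$ is a weak barrier at the boundary points that lie in $E$. Let $\Gamma$ be the Green function of $O$ with some pole, extended by zero, and let $B\subset O$ be a closed disk about the pole. Choose $\epsilon>0$ with $\epsilon\Gamma\le\min(u,v)$ on $\partial B$. By the maximum principle this inequality holds on $D\setminus B$.

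On $D\setminus B$ the function $u-\epsilon\Gamma$ is continuous, nonnegative, zero on $E$, and harmonic off $E$. So it is subharmonic, and $\Delta u\ge\epsilon\Delta\Gamma$ there. Likewise $\Delta v\ge\epsilon\Delta\Gamma$. Finally, $\Gamma$ is subharmonic on $D\setminus B$ and is not harmonic near a point of $\partial O\cap D$. So $\Delta\Gamma$ is a nonzero positive measure on $D\setminus B$. \BOX

The first rescaling is the usual construction of a tangent measure at a point of density.

\begin{lemma}\label{tangent}
Suppose $\Delta u$ and $\Delta v$ are not mutually singular. Then $\alpha$ and $\beta$ can be replaced by disks for which $\Delta v=c\,\Delta u\ne0$, where $c>0$ is a constant.
\end{lemma}

\pf{} Write $\mu=\Delta u$ and $\nu=\Delta v$. By the differentiation theorem for Radon measures (\cite{Ma}, Chapter 2), there are a point $t_0$ and constants $c,c_0>0$ such that, as $r\to0$,
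\begin{equation}\label{density}
|\nu-c\mu|\big(D(t_0,r)\big)=o\big(\mu(D(t_0,r))\big),\qquad \mu(D(t_0,r))\ge c_0r^2.
\end{equation}
The point $t_0$ lies in the supports of $\mu$ and $\nu$, so $u(t_0)=v(t_0)=0$. Let $M(r)$ be the mean of $u$ on the circle $|t-t_0|=r$. By Jensen's formula and \eqref{density}, $M(r)$ is bounded below by a multiple of $r^2$, and the corresponding mean of $v$ is $(c+o(1))M(r)$. The lower bound implies that there are radii $r_k\to0$ with $M(4r_k)\le17M(r_k)$. Put
\[u_k(s)=\frac{u(t_0+r_ks)}{M(r_k)},\qquad v_k(s)=\frac{v(t_0+r_ks)}{M(r_k)}.\]
These nonnegative subharmonic functions have bounded means on $|s|=4$. So they are locally uniformly bounded on $D(0,4)$, and the masses $\Delta u_k(D(0,3))$ are bounded. By \eqref{density}, $\Delta v_k-c\Delta u_k\to0$ on $D(0,3)$.

Choose $n_k$ with $1\le d_f^{n_k}M(r_k)<d_f$; then $n_k\to\infty$. Along the disks $f^{n_k}\circ\alpha(t_0+r_ks)$, the function $G_f^+$ equals $d_f^{n_k}M(r_k)u_k$, and $G_f^-\to0$. So a subsequence of these disks converges to a map $\alpha_\infty$, and $u_k$ converges locally uniformly to a positive multiple $u_\infty$ of $G^+_f\circ\alpha_\infty$. In the same way $v_k$ converges to a positive multiple $v_\infty$ of $G^+_g\circ\beta_\infty$.

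We have $\Delta v_\infty=c\Delta u_\infty$ on $D(0,3)$. This measure is nonzero, because $u_\infty(0)=0$ while $u_\infty$ has mean $1$ on the unit circle. Now reparametrize $D(0,3)$ by $\D$. \BOX

The second rescaling takes place at a point of $W^s(p)$.

\begin{lemma}\label{curve}
Suppose $\alpha$ meets $W^s(p)$ transversally at $\alpha(t_1)$, and near $t_1$ the support of $\Delta u$ lies in an embedded $C^1$ curve. Then $\supp\Delta U$ lies in a line through $0$.
\end{lemma}

\pf{} By Lemma \ref{rescale}, the curve passes through $t_1$, and the functions $d_f^nu(t_1+\kappa\lambda^{-n}s)$ converge to $U(s)$. Along a subsequence the rescaled curves converge to a line through $0$. Near any compact set disjoint from this line, the rescaled functions are eventually harmonic. \BOX

\pf{ of Theorem \ref{measures}} By Lemma \ref{tangent} we may assume that $v=cu+H$, where $H$ is harmonic and $\Delta u\ne0$. Both $u$ and $v$ vanish on $\supp\Delta u$, so $H$ does too. The measure $\Delta u$ has no atoms. So we may shrink the disk until $\alpha$ is an embedding and either $H\equiv0$ or $H$ has no critical point, while keeping $\Delta u\ne0$. By Theorem \ref{bls}, $\alpha$ meets $W^s(p)$ transversally at some point $\alpha(t_1)$. By Lemma \ref{rescale}, $H(t_1)=0$ and
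\[d_f^n\,u(t_1+\kappa\lambda^{-n}s)\to U(s).\]

If $H\not\equiv0$, then $\supp\Delta u$ lies in the smooth curve $\{H=0\}$. Lemma \ref{curve} and Corollary \ref{line} give $d_f<|\lambda|$, and therefore
\[d_f^n\,H(t_1+\kappa\lambda^{-n}s)=O\big((d_f/|\lambda|)^n\big)\to0.\]
In either case $d_f^n\,v(t_1+\kappa\lambda^{-n}s)\to cU(s)$, locally uniformly on $\C$.

Choose $m_n$ with $1\le d_g^{m_n}/d_f^n<d_g$. Along the maps $g^{m_n}\circ\beta(t_1+\kappa\lambda^{-n}s)$, the function $G^+_g$ is locally uniformly bounded and $G_g^-\to0$. A subsequence converges to an entire curve $\xi:\C\to K^-_g$ with $G^+_g\circ\xi=c'U$ for some $c'>0$. Theorem \ref{entire} now gives \eqref{conj}. \BOX

\pf{ of Theorem \ref{sets}} If $f$ and $g$ share a proper slice, apply Lemma \ref{common} and Theorem \ref{measures}. Conversely, \eqref{conj} implies $h(K^+_f)=K^+_g$, so the disks $\alpha$ and $h\circ\alpha$ give the same slice. \BOX

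\section{Real maps and holomorphic motions}

\pf{ of Corollary \ref{real}} By Theorem \ref{bls} and Lemma \ref{curve}, $\supp\Delta U$ lies in a line through $0$. We normalize $\psi$ so that this line is $\R$. By Corollary \ref{line}, $U(\bar t)=U(t)$.

Let $g$ be the H\'enon map obtained from $f$ by conjugating all coefficients, and put $\xi(t)=\overline{\psi(\bar t)}$. Then $\xi\in\cS_g(U)$. By Theorem \ref{entire}, $\xi=h\circ\psi$ for a polynomial automorphism $h$. The antiholomorphic polynomial map $\sigma(z)=\overline{h(z)}$ satisfies $\sigma\circ\psi(t)=\psi(\bar t)$. Since $\psi(\C)$ is Zariski dense, $\sigma$ is an involution.

This involution fixes each point of $\psi(\R)$. By Lemma \ref{rescale}, $\psi(\R)$ contains the transverse homoclinic points of $p$, so $\sigma$ fixes each point of $J^*$. Now let $f$ denote the original map rather than an iterate. The polynomial maps $\sigma\circ f\circ\sigma$ and $f$ agree on $J^*$, which is Zariski dense by Lemma \ref{degree}. So $\sigma$ commutes with $f$.

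The affine plane has no nontrivial real form \cite{K}. That is, a polynomial change of coordinates turns $\sigma$ into complex conjugation. In the new coordinates $f$ is real and $J^*\subset\R^2$. By \cite{BLS}, Theorem 10.1, the last condition is equivalent to $K^+\cap K^-\subset\R^2$, and also to $f|_{\R^2}$ having entropy $\log d$. \BOX

Finally we return to holomorphic motions. The motion below is the one that preserves the solenoid coordinate, as in \cite{Mu}, but it is constructed without hyperbolicity.

\pf{ of Corollary \ref{area}} For $a$ near $0$ the saddle persists, and $\lambda_a$ and $\psi_a$ depend holomorphically on $a$. The function $U_a(t)=G^+_a(\psi_a(t))$ is continuous in $(a,t)$, and pluriharmonic where it is positive. Passing to an iterate, we assume that the saddle is fixed and that $\lambda_0$ preserves each of the components $O_1,\dots,O_k$ of $\{U_0>0\}$.

Choose $s_j\in O_j$ and a simple path in $O_j$ from $s_j$ to $\lambda_0s_j$. For small $a$ we have $U_a>0$ near this path. So the component $O_j(a)$ of $\{U_a>0\}$ that contains $s_j$ is $\lambda_a$-invariant. Let $w_{j,a}:O_j(a)\to\mathbb H$ be its coordinate \eqref{w}.

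Near $\{0\}\times\text{(path)}$, the function $U_a(t)$ is the real part of a holomorphic function $W(a,t)$. Near $(0,s_j)$, the difference $W(a,\lambda_at)-d\,W(a,t)$ is an imaginary constant. So $w_{j,a}(t)$ differs from $W(a,t)$ by a constant, and it is holomorphic in $(a,t)$ near $(0,s_j)$. Its inverse $w_{j,a}^{-1}(w)$ is therefore jointly holomorphic near $(0,w_{j,0}(s_j))$. For each $a$ it is also holomorphic in $w\in\mathbb H$. By Hartogs' lemma it is jointly holomorphic for all small $a$ and all $w\in\mathbb H$.

The points $w_{j,a}^{-1}(1)$, $j=1,\dots,k$, are distinct for small $a$. By the uniqueness of \eqref{w}, the components $O_j(a)$ are distinct as well. Hence
\[\Psi_a=w_{j,a}^{-1}\circ w_{j,0}\quad\text{on }O_j\]
defines a holomorphic motion of $\{U_0>0\}$. It is conformal on this set, and $U_a\circ\Psi_a=U_0$.

By hypothesis $\{U_0>0\}$ has full measure in $\C$. By the $\lambda$-Lemma \cite{MSS}, $\Psi_a$ extends to a quasiconformal homeomorphism of $\C$. It is conformal almost everywhere, so it is affine. Thus $\psi_a\circ\Psi_a\in\cS_{f_a}(U_0)$, and Theorem \ref{entire} applies. \BOX

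\end{document}
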